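\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[proposition]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bp}{\mathbf p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sd}{\mathsf d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
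\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

\title[The Einstein relation to all orders]{The Einstein relation to all orders for reversible diffusions in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A reversible diffusion in a random environment acquires a limiting velocity when a constant force of strength $\lambda$ is applied. Bou-Rabee and Xu showed that the velocity divided by $\lambda$ approaches the diffusivity at a small algebraic rate. Under the same hypotheses, we prove that this ratio has a complete asymptotic expansion. It is a formal power series in $\lambda$ and $\lambda^d\log|\lambda|$ when the dimension $d$ is even, and in $\lambda$, $|\lambda|^d$ and $\lambda^{2d}\log|\lambda|$ when $d$ is odd. In every dimension $d\ge2$ there is an environment for which no coefficient vanishes. We also show that the velocity is real analytic away from zero force.
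\end{abstract}

\maketitle

\section{Introduction}

The Einstein relation identifies the linear response of a diffusing particle to a weak force: the mobility at zero force is the diffusivity. For reversible diffusions in an environment with a finite range of dependence, it was proved by Gantert, Mathieu and Piatnitski \cite{GMP} and made quantitative by Bou-Rabee and Xu \cite{BX}. This paper describes the nonlinear response. We expand the mobility to every order in the force (Theorem~\ref{t.main}) and determine exactly which powers and logarithms can occur (Theorem~\ref{t.sharp}).

\subsection{Setting}

Let $\ba$ be a random field of symmetric matrices and $V$ a random potential on $\R^d$. For a force $F\in\R^d$, let $X$ be the diffusion started at the origin with generator
\[
\cL^Ff=\tfrac12e^{2V}\nabla\cdot\bigl(e^{-2V}\ba\nabla f\bigr)+\ba F\cdot\nabla f\,.
\]
Under Assumption~\ref{a.env} below, the unforced process satisfies an invariance principle with a deterministic covariance matrix $\Sigma$. For $F\ne0$, the ratio $X(t)/t$ converges almost surely to a deterministic velocity $\ell(F)$; see \cite{Shen,GMP,BX}. We put $\ell(0)=0$. The \emph{mobility} in the direction of a unit vector $e$ is
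\[
\mu_e(\lambda)\coloneqq\frac{\ell(\lambda e)}{\lambda}\,,\qquad 0<|\lambda|\le1\,.
\]
Both signs of $\lambda$ are allowed. The Einstein relation is the statement $\mu_e(\lambda)\to\Sigma e$ as $\lambda\to0$.

\subsection{Main results}

Our hypotheses are those of \cite{BX}.

\begin{assumption}\label{a.env}
The dimension is $d\ge2$, and there are constants $\Lambda,r_0\ge1$ with the following properties. In every environment, $\Lambda^{-1}I\le\ba\le\Lambda I$, $|V|\le\Lambda$, and $\ba$ and $V$ are $\Lambda$-Lipschitz. The law of $(\ba,V)$ is invariant under the translations of $\R^d$, and the restrictions of $(\ba,V)$ to two Borel sets at distance greater than $r_0$ are independent.
\end{assumption}

Let $\kappa=1$ if $d$ is even and $\kappa=2$ if $d$ is odd. With $\N=\{0,1,\ldots\}$, let $\fM$ be the set of \emph{monomials}
\[
\begin{cases}
\lambda^n\,(\lambda^d\log|\lambda|)^k,\quad n,k\in\N, & \text{if $d$ is even},\\[1mm]
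\lambda^n\,|\lambda|^{jd}\,(\lambda^{2d}\log|\lambda|)^k,\quad n,k\in\N,\ j\in\{0,1\}, & \text{if $d$ is odd}.
\end{cases}
\]
The degree of a monomial is its total power of $|\lambda|$, logarithms being ignored.

\begin{theorem}\label{t.main}
Under Assumption~\ref{a.env}, the velocity $\ell$ is real analytic on $\R^d\setminus\{0\}$. For every unit vector $e$ there are vectors $c_\fm(e)\in\R^d$, $\fm\in\fM$, with constant term $c_1(e)=\Sigma e$, such that for all integers $N\ge1$ and $j\ge0$,
\begin{equation}\label{e.main}
\biggl|\frac{d^j}{d\lambda^j}\Bigl(\mu_e(\lambda)-\sum_{\deg\fm<N}c_\fm(e)\,\fm(\lambda)\Bigr)\biggr|
\le C|\lambda|^{N-j}\Bigl(\log\frac2{|\lambda|}\Bigr)^{\lfloor N/(\kappa d)\rfloor}
\qquad(0<|\lambda|\le1)\,.
\end{equation}
The constant $C$, and a bound for the coefficients in the sum, depend only on $(N,j,d,\Lambda,r_0)$.
\end{theorem}

No monomial can be removed from $\fM$.

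\begin{theorem}\label{t.sharp}
For every $d\ge2$ there is an environment satisfying Assumption~\ref{a.env} such that $e_1\cdot c_\fm(e_1)\ne0$ for every $\fm\in\fM$.
\end{theorem}

The main theorem of \cite{BX} bounds $|\mu_e(\lambda)-\Sigma e|$ by $\lambda^{\beta^*}$ for small $\lambda>0$, with an exponent $\beta^*<1/4$. Its authors conjecture the rate $\lambda$ for $d\ge3$ and $\lambda\sqrt{\log(1/\lambda)}$ for $d=2$. The first case of \eqref{e.main}, $N=1$ and $j=0$, gives the rate $|\lambda|$ in every dimension, and by Theorem~\ref{t.sharp} this is optimal. In the plane, logarithms enter one order later: the successive corrections to $\Sigma e$ are multiples of
\[
\lambda,\quad\lambda^2\log|\lambda|,\quad\lambda^2,\quad\lambda^3\log|\lambda|,\quad\lambda^3,\quad\lambda^4\log^2|\lambda|,\quad\ldots
\]
For $d=3$, the first nonsmooth term is $|\lambda|^3$ and the first logarithm is $\lambda^6\log|\lambda|$. In every dimension, $\lambda\mapsto\ell(\lambda e)$ is of class $C^d$, and in general not $C^{d+1}$. The series is asymptotic. We make no claim about its convergence, and we do not give closed formulas for its coefficients.

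\subsection{Proof strategy}

We study the velocity at a finite time scale through the Laplace transform
\begin{equation}\label{e.v}
v(F,z)\coloneqq z^2\int_0^\infty e^{-zt}\,\E^F[X(t)]\,dt\,,\qquad\Re z>0\,,
\end{equation}
where $\E^F$ is the annealed expectation. On the critical time scale $\lambda^{-2}$ the natural object is $\lambda^{-1}v(\lambda e,s\lambda^2)$, and the mobility is its limit as $s\downarrow0$. We expand this function for large fixed $s$, and then carry the expansion to $s=0$.

\subsubsection{Expansion at an intermediate scale}
For large $s$ the resolvent equation is coercive. We solve it exactly on length scales below $r\approx|\lambda|^{-1/2}$. What remains is a perturbation of the homogenized equation by a random operator, which is almost local and, by quantitative homogenization, is bounded by a negative power of $r$. Finitely many terms of the perturbation series therefore give any prescribed algebraic accuracy, whatever the ellipticity contrast. Each term is a finite-dimensional integral whose expansion is found by scaling.

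\subsubsection{Continuation to infinite time}
Regeneration shows that $\lambda^{-1}v(\lambda e,s\lambda^2)$ is bounded and holomorphic in $s$ near $0$, uniformly in $\lambda$. An error $O(|\lambda|^N)$ for large $s$ then becomes an error $O(|\lambda|^{\theta N})$ at $s=0$, for a fixed $\theta>0$. This would spoil an estimate of any one order, but it costs nothing when $N$ is arbitrary.

\subsection{Heuristic for the monomials}

A term of the perturbation series is an integral over several frequencies in $\R^d$. The region where exactly $a$ of them are of order $|\lambda|$ contributes $|\lambda|^{ad}$ times a power series in $\lambda$. A logarithm is created when two nested regions contribute the same function of $\lambda$. In even dimensions this can happen each time $a$ increases by one. In odd dimensions $|\lambda|^d$ is not a power of $\lambda$, so $a$ must increase by two. Lemma~\ref{l.feynman} makes this count rigorous.

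\subsection{Background}

Lebowitz and Rost \cite{LR} proved a form of the Einstein relation in which the force vanishes as time grows. The result of \cite{GMP} for a fixed force rests on a refinement of the regeneration times of Shen \cite{Shen}, and we use the same construction. The first-order response of the steady state is studied by Mathieu and Piatnitski \cite{MP} and, for random conductances, by Gantert, Guo and Nagel \cite{GGN}. Regularity of the speed in the bias is studied in \cite{BGN} for random conductances and in \cite{FS} in dimension one. The best published rate that we know for the present model is that of \cite{BX}, from which we also take the idea of working with a tilted resolvent at the critical scale. In the physics literature, Leitmann and Franosch \cite{LF} found a logarithmic term in the nonlinear response of the planar lattice Lorentz gas, at first order in the obstacle density.

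Perturbation series around a constant coefficient operator were used to study averaged Green functions by Conlon and Naddaf \cite{CN} and, at small contrast, by Bourgain \cite{Bou}, Kim and Lemm \cite{KL}, and Duerinckx, Lemm and Pagano \cite{DLP}. The recent preprint \cite{BS} announces a resolution of the related Bourgain--Spencer conjecture. These works concern the unforced operator, and we do not use their results. Their threshold $2d$ comes from a product of three propagators, as does our first logarithm in odd dimensions.

Several tools are classical. Splitting a propagator at an intermediate scale is the basic step of the renormalization group. Lemma~\ref{l.feynman} belongs to the theory of asymptotics of Feynman integrals \cite{Wei} and of push-forwards of polyhomogeneous functions \cite{Mel}; we prove it because we need the exact list of monomials. Analyticity in $F$ is obtained by the Bernstein--Siciak argument for separately analytic functions \cite{Sic}.

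\subsection{Outline of the paper}

Section~\ref{s.prelim} gives a criterion for the existence of an expansion and introduces the resolvent equation. Section~\ref{s.hom} records the corrector bounds. Section~\ref{s.res} expands the resolvent, and Section~\ref{s.ren} continues it to $z=0$. Theorems~\ref{t.main} and~\ref{t.sharp} are proved in Sections~\ref{s.proof} and~\ref{s.sharp}.

\section{Notation and preliminaries}\label{s.prelim}

\subsection{Notation}

We realize the environment on its canonical space $\Omega$, with expectation $\E$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $H^{-1}=H^{-1}(\R^d)$. Constants $c,C$ depend only on $(d,\Lambda,r_0)$ and on the orders of differentiation, decay, integrability or approximation under discussion. Set
\[
A\coloneqq e^{-2V}\ba,\qquad m\coloneqq e^{-2V},\qquad\text{so that}\qquad\cL^F=\frac1{2m}(\nabla+2F)\cdot A\nabla\,.
\]
Let $\bar m=\E[m(0)]$ and let $\bar A$ be the homogenized matrix of $A$. Then $\Sigma=\bar A/\bar m$; see \cite[Section~3]{GMP} or \cite[Section~2.3]{BX}.

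\subsection{Uniform expansions}

For $L\in\N\cup\{\infty\}$, let
\[
\fM_L\coloneqq\bigl\{\lambda^n|\lambda|^{ad}\log^k|\lambda|:\ n,a,k\in\N,\ \kappa k\le a\le L\bigr\}\,.
\]
Thus $\fM_\infty=\fM$. A family of functions $f$ on $[-1,1]\setminus\{0\}$ has a \emph{uniform expansion} in $\fM_L$ if there are coefficients $c_\fm(f)$, $\fm\in\fM_L$, each bounded over the family, such that
\[
\Bigl|f(\lambda)-\sum_{\deg\fm<N}c_\fm(f)\,\fm(\lambda)\Bigr|\le C_N|\lambda|^{N-1/2}\qquad\text{for every }N\ge1\,,
\]
with $C_N$ independent of $f$. The coefficients are unique. If $L$ is not mentioned, then $L=\infty$.

Given $L$, let $\cV_M$ be the span of the monomials of $\fM_L$ of degree at most $M$. This space is finite-dimensional and invariant under the dilations $q\mapsto q(r\,\cdot)$, $r>0$. For $\tau\in(0,1]$, put
\[
I_\tau\coloneqq\{\tau/4\le|\lambda|\le\tau\},\qquad\dist_{M,\tau}(f)\coloneqq\inf_{q\in\cV_M}\sup_{I_\tau}|f-q|\,.
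\]
The next lemma allows the approximation to be chosen afresh on each scale.

\begin{lemma}\label{l.crit}
A uniformly bounded family has a uniform expansion in $\fM_L$ if and only if, for every $N$, there are $M$ and $C$ such that $\dist_{M,\tau}(f)\le C\tau^N$ for all $f$ in the family and all $\tau\in(0,1]$.
\end{lemma}

\begin{proof}
Necessity is clear. Conversely, fix $N$ and choose $q_i\in\cV_M$ with $|f-q_i|\le C2^{-iN}$ on $I_{2^{-i}}$. Distinct monomials differ in parity, degree or power of the logarithm, so they are linearly independent on $\{1/4\le|\lambda|\le1/2\}$. On this set $q_0$ is bounded and $(q_{i+1}-q_i)(2^{-i}\,\cdot)=O(2^{-iN})$, so the same bounds hold for their coefficients. Undoing the dilation, a coefficient of degree $j$ of $q_{i+1}-q_i$ is $O((1+i)^M2^{i(j-N)})$.

If $j<N$, the corresponding coefficient of $q_i$ converges to a limit $c_\fm$, with an error of the same order. If $j\ge N$, it is $O((1+i)^{M+1}2^{i(j-N)})$. Hence
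\[
\Bigl|f-\sum_{\deg\fm<N}c_\fm\fm\Bigr|\le C(1+i)^{2M+1}2^{-iN}\qquad\text{on }I_{2^{-i}}\,.
\]
By uniqueness, the $c_\fm$ do not depend on $N$.
\end{proof}

We use the two-constants theorem \cite[Section~4.3]{Ran} in the following form. Let $U\subset\CC$ be a bounded convex open set, $J\subset U$ a compact real interval of positive length, and $K\subset U$ a compact set. There is $\theta\in(0,1)$ such that every bounded holomorphic function on $U$ satisfies
\begin{equation}\label{e.two}
\sup_K|h|\le\bigl(\sup_J|h|\bigr)^\theta\bigl(\sup_U|h|\bigr)^{1-\theta}\,.
\end{equation}
If $K$ is a disc centered at an interior point of $J$, one can let $\theta\to1$ as its radius tends to zero.

\begin{lemma}\label{l.cont}
Consider a uniformly bounded family of functions $f_s(\lambda)$ that are holomorphic in $s\in U$. If the $f_s$, $s\in J$, have a uniform expansion, then so do the $f_s$, $s\in K$, for every compact $K\subset U$. The coefficients are holomorphic in $s\in U$.
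\end{lemma}

\begin{proof}
By Cauchy's estimates, $s\mapsto f_s$ is holomorphic with values in the Banach space $\ell^\infty(I_\tau)/\cV_M$, whose norm is $\dist_{M,\tau}$. Compose it with linear functionals of norm one and apply \eqref{e.two}. A bound $\dist_{M,\tau}(f_s)\le C\tau^N$ on $J$ gives the bound $C\tau^{\theta N}$ on $K$. Since $\theta$ does not depend on $N$, Lemma~\ref{l.crit} applies.

To recover the coefficients, take the even or odd part of $f_s$, subtract the terms already found, divide by the largest remaining monomial of that parity, and let $\lambda\to0$. By induction, each coefficient is a locally uniform limit of holomorphic functions of $s$.
\end{proof}

\subsection{The resolvent equation}\label{ss.resolvent}

Fix a unit vector $p$. The function $\cL^F(p\cdot x)$ is bounded. For $\Re z>0$, let $u=(z-\cL^F)^{-1}\cL^F(p\cdot x)$. This field is stationary and bounded, and $\nabla u$ is bounded by interior $W^{2,q}$ estimates. It satisfies
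\begin{equation}\label{e.res}
2zmu-(\nabla+2F)\cdot A(p+\nabla u)=0\,,\qquad p\cdot v(F,z)=z\,\E[u]\,,
\end{equation}
where the second identity follows from It\^o's formula. Consequently
\begin{equation}\label{e.weak}
\E\bigl[2zmu\bar\psi+(\nabla\bar\psi-2F\bar\psi)\cdot A(p+\nabla u)\bigr]=0
\end{equation}
for every stationary $\psi$ with $\E[|\psi|^2+|\nabla\psi|^2]<\infty$.

For a large constant $s_0=s_0(d,\Lambda)\ge1$, let
\[
\mathcal O\coloneqq\bigl\{(F,z)\in\CC^d\times\CC:\ |\arg z|<3\pi/4,\ |z|>s_0|F|^2/8\bigr\}\,.
\]
On $\mathcal O$, multiply the sesquilinear form in \eqref{e.weak} by $e^{-i(\arg z)/2}$. The real part of the resulting quadratic form is at least $c\,\E[|\nabla u|^2+|z||u|^2]$, because the term containing $F$ is at most $Cs_0^{-1/2}\E[|\nabla u|^2+|z||u|^2]$. By the Lax--Milgram lemma, \eqref{e.weak} has a unique solution for $(F,z)\in\mathcal O$, and it depends holomorphically on $(F,z)$. This extends $v$ holomorphically to $\mathcal O$, with
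\begin{equation}\label{e.energy}
\E\bigl[|\nabla u|^2+|z||u|^2\bigr]\le C,\qquad|v(F,z)|\le C|z|^{1/2}\qquad\text{on }\mathcal O\,.
\end{equation}
The same argument shows that on $\mathcal O$ the function $v$ is continuous under uniform convergence of the coefficients.

\section{Inputs from quantitative homogenization}\label{s.hom}

We need only an algebraic rate of sublinearity for the correctors. The following statement is a weak form of \cite[Corollary~2]{GO}, where $\langle x\rangle^{1/2}$ is replaced by $\log^{1/2}(2+|x|)$ for $d=2$ and by $1$ for $d\ge3$. See also \cite[Chapters~4 and~6]{AKM}.

\begin{proposition}\label{p.GO}
For $\zeta'\in\R^d$ with $|\zeta'|\le1$, there are a scalar field $\phi$ and a skew-symmetric matrix field $\sigma$, with stationary square integrable gradients, such that
\[
\mathbf g\coloneqq A(\zeta'+\nabla\phi)-\bar A\zeta'=\nabla\cdot\sigma\,,\qquad\nabla\cdot\mathbf g=0\,,
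\]
and, for every $q<\infty$ and $x\in\R^d$,
\[
\E\bigl[\|(\phi,\sigma)\|_{L^2(B_1(x))}^q\bigr]^{1/q}\le C_q\langle x\rangle^{1/2}\,.
\]
\end{proposition}

For $r\ge1$, write $\phi_r=r^{-1}\phi(r\,\cdot)$, $\sigma_r=r^{-1}\sigma(r\,\cdot)$, $\mathbf g_r=\mathbf g(r\,\cdot)$ and $m_r=m(r\,\cdot)$.

\begin{lemma}\label{l.weak}
For every Schwartz function $\psi$ and every $q<\infty$, the random variable
\[
\mathcal X_\psi\coloneqq\|\psi\phi_r\|_{L^2}+\|\psi\mathbf g_r\|_{H^{-1}}+\|\psi(m_r-\bar m)\|_{H^{-1}}
\]
satisfies $\|\mathcal X_\psi\|_{L^q(\Omega)}\le C_{\psi,q}\,r^{-1/2}$.
\end{lemma}

\begin{proof}
Let $q\ge2$. By Minkowski's inequality and Proposition~\ref{p.GO}, the $L^{q/2}(\Omega)$ norm of $\|\langle\cdot\rangle^{-d-1}(\phi_r,\sigma_r)\|_{L^2}^2$ is at most
\[
Cr^{-d-2}\int\langle y/r\rangle^{-2d-2}\langle y\rangle\,dy\le Cr^{-1}\,.
\]
Since $\psi\mathbf g_r=\nabla\cdot(\psi\sigma_r)-\sigma_r\nabla\psi$, this bounds the first two terms.

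For the third, let $\tilde m$ be obtained by averaging $m_r$ over each cube of a grid of mesh $r^{-1/2}$. For $f\in H^1$, Poincar\'e's inequality gives
\[
\Bigl|\int(m_r-\tilde m)\psi f\Bigr|\le Cr^{-1/2}\|\nabla(\psi f)\|_{L^1}\le Cr^{-1/2}\|f\|_{H^1}\,.
\]
The value $\tilde m(x)$ is an average of $m$ over a cube of side $r^{1/2}$. By finite range of dependence, $\|\tilde m(x)-\bar m\|_{L^q(\Omega)}\le Cr^{-d/4}\le Cr^{-1/2}$. Minkowski's inequality gives the same bound for $\|\psi(\tilde m-\bar m)\|_{L^2}$.
\end{proof}

\section{Expansion of the tilted resolvent}\label{s.res}

This section proves the expansion in the coercive regime.

\begin{proposition}\label{p.res}
The functions $\lambda\mapsto\lambda^{-1}v(\lambda e,s\lambda^2)$ have an expansion with constant term $\Sigma e$. It is uniform over $s\in[s_0,2s_0]$, unit vectors $e$, and laws satisfying Assumption~\ref{a.env} with given $(d,\Lambda,r_0)$.
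\end{proposition}

Subsection~\ref{ss.setup} rewrites the resolvent equation in terms of a random kernel $W$. Subsection~\ref{ss.kernel} shows that $W$ is local and small. Subsection~\ref{ss.feynman} expands a class of deterministic integrals, and Subsection~\ref{ss.series} combines these facts.

\subsection{Setup}\label{ss.setup}

Define the $(d+1)\times(d+1)$ matrices
\[
\sA\coloneqq\begin{pmatrix}A&0\\-2(Ae)^{\mathsf T}&2sm\end{pmatrix},\qquad
\bar\sA\coloneqq\begin{pmatrix}\bar A&0\\-2(\bar Ae)^{\mathsf T}&2s\bar m\end{pmatrix}.
\]
They are bounded, and we take $s_0$ large enough that their symmetric parts are at least $cI$. Fix $r\ge1$, and put $\sA_r=\sA(r\,\cdot)$ and $\sB=\sA_r-\bar\sA$. The field $\sB$ has range of dependence at most $r_0$. No constant below depends on $r$.

For $\eps\in[-1,1]$, let $Df=(\nabla f,\eps f)$, with adjoint $D^*(f',f_0)=-\nabla\cdot f'+\eps f_0$. The operator $\Gamma=D(D^*\bar\sA D)^{-1}D^*$ is the Fourier multiplier with symbol
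\[
\gamma(\xi,\eps)=\frac{\sd\,\sd^*}{\sd^*\bar\sA\sd}\,,\qquad\sd=(i\xi,\eps)\,.
\]
This symbol is smooth on $\R^{d+1}\setminus\{0\}$ and satisfies
\begin{equation}\label{e.homog}
\gamma(a\xi,a\eps)=\gamma(\xi,\eps)\qquad\text{for every }a\in\R\setminus\{0\}\,.
\end{equation}
Fix an even function $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$. We also write $\chi$ for the corresponding multiplier, which is convolution with a Schwartz function $\varphi$. Split
\[
\Gamma=\Gamma_{\rm hi}+\chi\Gamma_{\rm lo}\chi\,,
\]
where $\Gamma_{\rm hi}$ has symbol $(1-\chi^2)\gamma$ and $\Gamma_{\rm lo}$ has symbol $\chi(\xi/2)\gamma(\xi,\eps)$. All derivatives of the first symbol in $(\xi,\eps)$ are bounded. For $\eps\ne0$, a dyadic decomposition writes the second as a sum of $O(\log(2/|\eps|))$ dilates of functions in a bounded subset of $C_c^\infty$. Its kernel therefore satisfies
\begin{equation}\label{e.L1}
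\int|\Gamma_{\rm lo}(x)|\,dx\le C\log(2/|\eps|)\,.
\end{equation}

Call a family of operators \emph{local} if, for each $k\in\mathbb Z$, it is bounded for the norm $\|\langle\cdot-y\rangle^kf\|_{L^2}$, uniformly in $y\in\R^d$ and in all parameters.

\begin{lemma}\label{l.inverse}
For every Borel set $U\subseteq\R^d$, the operator $1+\Gamma_{\rm hi}\mathbf 1_U\sB$ is invertible on $L^2(\R^d;\CC^{d+1})$. Its inverse $R_U$ is local, and so is each derivative $\partial_\eps^jR_U$.
\end{lemma}

\begin{proof}
Write $\sB'=\mathbf 1_U\sB$. At each point $\bar\sA+\sB'$ is either $\sA_r$ or $\bar\sA$, so it is coercive. Let $\vartheta=a(1-\chi^2)$ with $a\in[0,1]$, and suppose that $f+\vartheta\Gamma\sB'f=g$. Put $h=-\Gamma\sB'f$, so that $f=g+\vartheta h$. At each frequency, $h$ is parallel to $\sd$ and $\bar\sA h+\sB'f$ is orthogonal to $\sd$. Testing the latter against $\vartheta h$ gives
\[
\bigl(\vartheta h,(\bar\sA+\sB')\vartheta h\bigr)+\bigl(\vartheta(1-\vartheta)h,\bar\sA h\bigr)=-(\vartheta h,\sB'g)\,.
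\]
The second term has nonnegative real part. Hence $\|\vartheta h\|_{L^2}\le C\|g\|_{L^2}$ and $\|f\|_{L^2}\le C\|g\|_{L^2}$. The method of continuity in $a$ gives invertibility, with $\|R_U\|\le C$.

For an operator $S$, let $S^\eta=e^{-i\eta\cdot x}Se^{i\eta\cdot x}$. This conjugation fixes $\sB'$ and translates the symbol of $\Gamma_{\rm hi}$. By the formula for the derivative of an inverse, $R_U^\eta$ is smooth in $(\eta,\eps)$ in operator norm, with bounded derivatives. For $S=\partial_\eps^jR_U$, differentiating the identity $e^{-i\eta\cdot(x-y)}S=S^\eta e^{-i\eta\cdot(x-y)}$ at $\eta=0$ gives the weighted bounds for $k\ge0$. The same argument applies to $S^*$, and the bounds for $k<0$ follow by duality.
\end{proof}

In particular these operators act on bounded functions, and identities between them extend from $L^2$ to the weighted spaces by density. Write $R=R_{\R^d}$, and define
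\[
W\coloneqq\chi\,\sB R\,\chi\,,\qquad W_U\coloneqq\chi\,\mathbf 1_U\sB R_U\,\chi\,.
\]
The kernel of $W$ is $W(x,y)=\int\varphi(x-\cdot)\,\sB R\,\varphi(\cdot-y)$. Its law is invariant under simultaneous translations of $x$ and $y$.

We now return to \eqref{e.res}, with $F=\lambda e$ and $z=s\lambda^2$. Suppose that $\eps=r\lambda$ satisfies $0<|\eps|\le1$. Set
\[
\bp=(p,0),\qquad u_r=r^{-1}u(r\,\cdot),\qquad E=\bp+Du_r=\bigl(p+\nabla u,\lambda u\bigr)(r\,\cdot),\qquad Y=\chi\sB E\,.
\]
Equation \eqref{e.res} says that $D^*\sA_rE=0$. Hence $\Gamma\sA_rE=0$, and since $\Gamma\bar\sA D=D$,
\[
E+\Gamma\sB E=\bp'\,,\qquad\bp'\coloneqq\bp-\gamma(0,1)\bar\sA\bp\,.
\]
The constant vector $\bp'$ does not depend on $\lambda$ or $r$. As $\chi\bp'=\bp'$, the last equation reads $(1+\Gamma_{\rm hi}\sB)E=\chi(\bp'-\Gamma_{\rm lo}Y)$. Applying $\chi\sB R$, and recalling \eqref{e.energy}, we obtain
\begin{equation}\label{e.Y}
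Y=W\bp'-W\Gamma_{\rm lo}Y\,,\qquad\E|Y(x)|^2\le C\,.
\end{equation}
Finally, \eqref{e.weak} with $\psi=1$ says that the last component of $\E[\sA_rE]=\bar\sA\,\E[E]+\E[Y]$ vanishes. Since $\E[\nabla u]=0$, this means
\begin{equation}\label{e.vY}
\lambda^{-1}p\cdot v(\lambda e,s\lambda^2)=p\cdot\Sigma e-\frac1{2\bar m}\E[Y_{d+1}(0)]\,.
\end{equation}

\subsection{Locality and smallness of the kernel}\label{ss.kernel}

\begin{lemma}[Locality]\label{l.local}
For all $j,k\in\N$, we have $|\partial_\eps^jW(x,y)|\le C\langle x-y\rangle^{-k}$ in every environment. Moreover, let $\mathcal K$ be the joint cumulant of one entry from each of $W(x_1,y_1),\ldots,W(x_n,y_n)$, and let $\Delta$ be the diameter of $\{x_1,y_1,\ldots,x_n,y_n\}$. Then $|\partial_\eps^j\mathcal K|\le C_n\langle\Delta\rangle^{-k}$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{l.inverse}, and it holds for $W_U$ too. The resolvent identity gives
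\[
\sB R-\mathbf 1_U\sB R_U=(1-\sB R\,\Gamma_{\rm hi})\,\mathbf 1_{U^c}\sB R_U\,.
\]
For $U=B_\rho(y)$, locality of $R_U$ and of its derivatives therefore yields
\begin{equation}\label{e.approx}
|\partial_\eps^j(W-W_{B_\rho(y)})(x,y)|\le C\rho^{-k}\,.
\end{equation}

To bound $\mathcal K$ we may assume $\Delta>9nr_0$. If $|x_i-y_i|\ge\Delta/3$ for some $i$, the first bound suffices. Otherwise the $y_i$ can be divided into two nonempty groups at distance at least $\Delta/(3n)$. Replace each $W(x_i,y_i)$ by $W_{B_\rho(y_i)}(x_i,y_i)$, with $\rho=\Delta/(9n)$. The two groups become independent, so the new cumulant is zero for every $\eps$. Multilinearity and \eqref{e.approx} complete the proof.
\end{proof}

\begin{lemma}[Smallness]\label{l.small}
For every $q<\infty$, we have $\|W(x,y)\|_{L^q(\Omega)}\le C_q\,r^{-1/4}\langle x-y\rangle^{-d-1}$.
\end{lemma}

\begin{proof}
By stationarity we may take $y=0$. Fix a unit vector $\zeta=(\zeta',\zeta_0)\in\R^{d+1}$. Use the correctors associated with $\zeta'$, and let $\mathcal X$ be the sum of the $\mathcal X_\psi$ of Lemma~\ref{l.weak} over $\psi=\varphi,\partial_1\varphi,\ldots,\partial_d\varphi$. We compare $R(\varphi\zeta)$ with the two-scale expansion
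\[
E_0\coloneqq\varphi\zeta+D(\varphi\phi_r)=\varphi\,(\zeta'+\nabla\phi_r,\zeta_0)+\phi_rD\varphi\,,
\]
which is almost surely in $L^2$. Its flux error is
\[
Q\coloneqq\sA_rE_0-\bar\sA\varphi\zeta=\varphi\,\bigl(\mathbf g_r,\,-2e\cdot\mathbf g_r+2s\zeta_0(m_r-\bar m)\bigr)+\phi_r\sA_rD\varphi\,.
\]
Since $\nabla\cdot(\varphi\mathbf g_r)=\nabla\varphi\cdot\mathbf g_r$, we have $\|Q\|_{H^{-1}}+\|D^*Q\|_{H^{-1}}\le C\mathcal X$. Also $\sB E_0=Q-\bar\sA D(\varphi\phi_r)$. Hence $\|\sB E_0\|_{H^{-1}}\le C\mathcal X$ and
\[
(1+\Gamma_{\rm hi}\sB)E_0=\varphi\zeta+\chi^2D(\varphi\phi_r)+\Gamma_{\rm hi}Q\,.
\]
The last term is obtained from $D^*Q$ by a multiplier of size $O(\langle\xi\rangle^{-1})$. So the last two terms have $L^2$ norm at most $C\mathcal X$, and $\|R(\varphi\zeta)-E_0\|_{L^2}\le C\mathcal X$. It follows that
\[
|W(x,0)\zeta|\le\|\varphi\|_{H^1}\|\sB R(\varphi\zeta)\|_{H^{-1}}\le C\mathcal X\,.
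\]
Take the geometric mean with the bound $C\langle x\rangle^{-2d-2}$ of Lemma~\ref{l.local}, and apply Lemma~\ref{l.weak}.
\end{proof}

\subsection{Integrals of homogeneous symbols}\label{ss.feynman}

A linear form $l$ on $\R^L$ acts on $k=(k_1,\ldots,k_L)\in(\R^d)^L$ by $l(k)=\sum_al(e_a)k_a\in\R^d$.

\begin{lemma}\label{l.feynman}
Let $l_1,\ldots,l_n$ be linear forms on $\R^L$, possibly zero. Let $\gamma_1,\ldots,\gamma_n$ be smooth functions on $\R^{d+1}\setminus\{0\}$ satisfying \eqref{e.homog}. Let $w(k,\eps)$ be smooth on $\R^{dL}\times[-1,1]$, and supported in a fixed ball in $k$. Then
\[
\mathcal I(\eps)\coloneqq\int_{\R^{dL}}w(k,\eps)\,\Pi(k,\eps)\,dk\,,\qquad\Pi(k,\eps)\coloneqq\prod_{i=1}^n\gamma_i(l_i(k),\eps)\,,
\]
has an expansion in $\fM_L$. It is uniform when $w$ and the $\gamma_i$ range over bounded sets of smooth functions.
\end{lemma}

\begin{proof}
We use induction on $L$. If $L=0$, then $\Pi$ is constant and Taylor's formula applies. Let $L\ge1$.

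\emph{Step 1.} Suppose that $w$ vanishes for $k$ in a fixed neighborhood of $0$. We claim that $\mathcal I$ has a uniform expansion in $\fM_{L-1}$. By a partition of unity, we may assume that $w$ is supported near a point $k^0\ne0$. The factors with $l_i(k^0)\ne0$ are smooth there and can be absorbed into $w$. The remaining forms annihilate $k^0$, so they span a space of dimension $L'<L$. After a linear change of variables they depend only on $k_1,\ldots,k_{L'}$. Integrate $w$ in the other variables and apply the induction hypothesis.

\emph{Step 2.} For general $w$ we check the criterion of Lemma~\ref{l.crit}. Fix $N$, and an even $\psi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}\subset\R^{dL}$. Step~1 handles $(1-\psi)w$. Write $w$ as its Taylor polynomial in $(k,\eps)$ of degree $N-1$ at the origin, plus a remainder $\tilde w$.

We first treat $\psi\tilde w$. Given $\tau$, let $\rho_*$ be the power of two in $[\tau,2\tau)$. With $\psi_1=\psi-\psi(2\,\cdot)$, we have
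\[
\psi=\psi(\cdot/\rho_*)+\sum_{\rho_*<\rho\le1}\psi_1(\cdot/\rho)\,,
\]
where $\rho$ runs over powers of two. On $I_\tau$ the first piece contributes $O(\tau^N)$. By \eqref{e.homog}, the piece of scale $\rho$ contributes
\[
\rho^{dL+N}\int\rho^{-N}\tilde w(\rho k,\rho\eps')\,\psi_1(k)\,\Pi(k,\eps')\,dk\,,\qquad\eps'=\eps/\rho\in[-1,1]\,.
\]
The functions $\rho^{-N}\tilde w(\rho k,\rho\eps')\psi_1(k)$ are bounded in $C^\infty$. By Step~1 and dilation invariance, this contribution differs from an element of $\cV_N$ by at most $C\rho^{dL+N}|\eps'|^N\le C\rho^{dL}\tau^N$. These errors sum to $O(\tau^N)$.

\emph{Step 3.} Since $\eps\,\fM_L\subset\fM_L$, it remains to treat $w=k^\alpha\psi(k)$. Substituting $\eps k$ for $k$ gives
\[
\mathcal I(\eps)=\mathfrak p(\eps)h(\eps),\qquad\mathfrak p(\eps)=\eps^{|\alpha|}|\eps|^{dL}\in\fM_L,\qquad h(\eps)=\int k^\alpha\psi(\eps k)\,\Pi(k,1)\,dk\,,
\]
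and $h$ is even. The function $\mathcal I_1(\eps)=\mathfrak p(\eps)\,\eps h'(\eps)$ is the integral associated with $k^\alpha\,k\cdot\nabla\psi(k)$. By Step~1 it has an expansion in $\fM_{L-1}$. Only monomials with the parity of $\mathfrak p$ occur, and we write these as $\fm=\mathfrak p\,|\eps|^j\log^b|\eps|$ with $j\in\mathbb Z$. Insert the expansion of $\mathcal I_1$, with remainder $O(|\eps|^N)$, in
\[
\mathcal I(\eps)=\mathfrak p(\eps)h(\tau)-\mathfrak p(\eps)\int_{|\eps|}^\tau\frac{\mathcal I_1(\rho)}{\mathfrak p(\rho)}\,\frac{d\rho}\rho\qquad(\eps\in I_\tau)\,.
\]
The remainder contributes $O(\tau^N)$. A monomial with $j\ne0$ contributes a combination of $\mathfrak p$ and of the $\mathfrak p\,|\eps|^j\log^{b'}|\eps|$ with $b'\le b$, which all belong to $\fM_L$.

A monomial with $j=0$ contributes a combination of $\mathfrak p$ and $\mathfrak p\log^{b+1}|\eps|$. In this case $\fm\in\fM_{L-1}$ means that $\mathfrak p=\eps^{n'}|\eps|^{ad}$ for some $n'$ and some $a$ with $\kappa b\le a<L$. Then $|\eps|^{(L-a)d}$ is a power of $\eps$, so $(L-a)d$ is even and $L-a\ge\kappa$. Thus $\kappa(b+1)\le L$, and $\mathfrak p\log^{b+1}|\eps|\in\fM_L$.
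\end{proof}

\subsection{The perturbation series}\label{ss.series}

\begin{lemma}\label{l.terms}
For every $n\in\N$, the function
\[
\mathsf M_{n,r}(\eps)\coloneqq\E\bigl[\bigl((W\Gamma_{\rm lo})^nW\bp'\bigr)(0)\bigr]
\]
has an expansion in $\eps$, uniformly in $r\ge1$, $s$, $e$, $p$ and the law of the environment.
\end{lemma}

\begin{proof}
Suppressing matrix indices and setting $x_0=0$, we must expand
\[
\int\E\Bigl[\prod_{i=0}^nW(x_i,y_i)\Bigr]\prod_{i=1}^n\Gamma_{\rm lo}(y_{i-1}-x_i)\,dx_1\cdots dx_n\,dy_0\cdots dy_n\,.
\]
The expectation is a sum, over partitions of $\{0,\ldots,n\}$, of products of cumulants. Fix a partition and let $P(i)$ be the block containing $i$. Give each block $P$ the base point $z_P=x_{\min P}$. Let $\zeta$ collect the positions of all the other points relative to the base points of their blocks. By stationarity, the product of cumulants is a function $\Phi(\zeta,\eps)$. By Lemma~\ref{l.local}, it decays faster than any power of $|\zeta|$, as do its derivatives in $\eps$.

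We have $y_{i-1}-x_i=z_{P(i-1)}-z_{P(i)}+\zeta_i'$, where $\zeta'$ is linear in $\zeta$. Since $z_{P(0)}=0$, the map $z\mapsto(z_{P(i-1)}-z_{P(i)})_{1\le i\le n}$ is injective. Its image has the form $\Xi\otimes\R^d$, for a subspace $\Xi\subseteq\R^n$. For $\eps\ne0$ the kernel $\Gamma_{\rm lo}$ is a Schwartz function. Fourier inversion, applied to the integral in $z$, shows that the partition contributes a constant multiple of
\[
\int_{\Xi^\perp\otimes\R^d}\Bigl(\int\Phi(\zeta,\eps)\,e^{i\xi\cdot\zeta'}\,d\zeta\Bigr)\prod_{j=1}^n\chi(\xi_j/2)\,\gamma(\xi_j,\eps)\,d\xi\,.
\]
The inner integral is smooth in $(\xi,\eps)$, with uniformly bounded derivatives. In a basis of $\Xi^\perp$, this is an integral of the type treated in Lemma~\ref{l.feynman}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.res}]
Iterate \eqref{e.Y} $n$ times. Estimate the remainder $(-W\Gamma_{\rm lo})^nY$ by H\"older's inequality on $\Omega$, using Lemma~\ref{l.small} with $q=2n$ and \eqref{e.L1}. This gives
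\begin{equation}\label{e.series}
\Bigl|\E[Y(0)]-\sum_{j<n}(-1)^j\mathsf M_{j,r}(r\lambda)\Bigr|\le C_n\Bigl(r^{-1/4}\log\frac2{r|\lambda|}\Bigr)^n\,.
\end{equation}
Given $N$ and $\tau\in(0,1]$, choose $r=\tau^{-1/2}$ and $n=8N+1$. For $\lambda\in I_\tau$ we have $\tau^{1/2}/4\le r|\lambda|\le\tau^{1/2}$, so the right side of \eqref{e.series} is at most $C\tau^N$. By Lemma~\ref{l.terms} and dilation invariance, each function $\lambda\mapsto\mathsf M_{j,r}(r\lambda)$ is within $C\tau^N$ of $\cV_{2N}$ on $I_\tau$. By \eqref{e.vY}, the same is true of $\lambda^{-1}p\cdot v(\lambda e,s\lambda^2)$. This function does not depend on $r$, and it is bounded by \eqref{e.energy}. Lemma~\ref{l.crit} gives the expansion.

Finally, $|\mathsf M_{0,r}|\le Cr^{-1/4}$. So \eqref{e.series} with $n=1$ and the same choice of $r$ shows that $\E[Y(0)]\to0$ as $\lambda\to0$. By \eqref{e.vY}, the constant term is $\Sigma e$.
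\end{proof}

\section{Renewal and analytic continuation}\label{s.ren}

This section shows that $v(F,\cdot)$ has no singularity at $z=0$. The regeneration structure controls the process at a discrete set of times, and the Poisson summation formula converts this into information on the Laplace transform.

For $0<|F|\le1$, set $h=(s_0|F|^2)^{-1}$ and $Z_n=|F|X(nh)$. The following facts are Lemma~4.5, Theorem~5.6 and Lemmas~5.7--5.8 of \cite{GMP}; see also \cite[Section~5]{BX}. We apply them to $t\mapsto X(t/s_0)$, which is the diffusion with coefficients $(\ba/s_0,V)$ and force $F$. In those references, regeneration times are multiples of $|F|^{-2}$, and a block records the whole path except for the interior of its last time step. It therefore records all the positions used here.

\begin{lemma}[Regeneration]\label{l.regen}
Suppose in addition that $\ba$ and $V$ are smooth, and let $0<|F|\le1$.
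\begin{enumerate}
\item[(i)] For $t\ge0$, we have $\E^F|X(t)|^2\le C(|F|^{-1}+|F|t)^2$.
\item[(ii)] On an extension of the annealed probability space, there are random integers $0=\tau_0<\tau_1<\cdots$ such that the finite sequences
\[
(Z_{\tau_k+n}-Z_{\tau_k})_{0\le n\le\tau_{k+1}-\tau_k}\,,\qquad k\ge0\,,
\]
are independent. For $k\ge1$, their common law is that of the sequence with $k=0$, conditioned on an event of probability at least $c$.
\item[(iii)] The probability that $\tau_1\ge n$ is at most $Ce^{-cn}$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{p.cont}
There is a bounded convex open set $U\supset[0,2s_0]$ in $\CC$, depending only on $(d,\Lambda,r_0)$, with the following property. If $0<\lambda\le1$ and $F\in\R^d$ satisfies $\lambda/2\le|F|\le2\lambda$, then $s\mapsto\lambda^{-1}v(F,s\lambda^2)$ extends holomorphically to $U$. The extension is bounded by $C$, and its value at $s=0$ is $\ell(F)/\lambda$.
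\end{proposition}

\begin{proof}
For $\rho\ge1$, the process $\rho X(\cdot/\rho^2)$ has force $F/\rho$, in an environment satisfying Assumption~\ref{a.env} with range $\rho r_0$. We may therefore suppose $|F|\le1$. We first assume that the coefficients are smooth, and show that $v(F,\cdot)$ extends to a disc $\{|z|<c|F|^2\}$ with $|v|\le C|F|$.

\emph{Step 1.} For $k=0,1$, define
\[
\pi_k(w)=\E^F\bigl[w^{\tau_{k+1}-\tau_k}\bigr],\qquad g_k(w)=\E^F\Bigl[\sum_{n=1}^{\tau_{k+1}-\tau_k}w^n(Z_{\tau_k+n}-Z_{\tau_k+n-1})\Bigr]\,.
\]
By Lemma~\ref{l.regen} and the Cauchy--Schwarz inequality, their Taylor coefficients of order $n$ are at most $Cne^{-cn}$. So these functions are holomorphic and bounded on a disc $\{|w|<1+c\}$. Decomposing the path into blocks gives, for $|w|<1$,
\[
\mathcal G(w)\coloneqq(1-w)^2\sum_{n\ge0}w^n\,\E^F[Z_n]=(1-w)g_0(w)+\pi_0(w)g_1(w)\,\frac{1-w}{1-\pi_1(w)}\,.
\]
We have $\pi_1(1)=1$, $\pi_1'(1)\ge1$, and $|\pi_1''|\le C$ near $1$. Hence $\mathcal G$ extends holomorphically to a disc $\{|w-1|<c\}$, with $|\mathcal G|\le C$.

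\emph{Step 2.} Let $\Re z>0$, and put $z_j=z+2\pi ij/h$. Extend $t\mapsto e^{-zt}\E^F[X(t)]$ by zero to $t<0$. Its periodization with period $h$ is continuous, with Fourier coefficients $h^{-1}z_j^{-2}v(F,z_j)$. These are $O(|j|^{-3/2})$ by \eqref{e.energy}. Summing the Fourier series at $t=0$ gives
\[
v(F,z)=s_0|F|\Bigl(\frac{zh}{1-e^{-zh}}\Bigr)^2\mathcal G(e^{-zh})-z^2\sum_{j\ne0}\frac{v(F,z_j)}{z_j^2}\,.
\]
For $|z|<c|F|^2$, the first term is holomorphic and bounded by $C|F|$, by Step~1. For such $z$ and $j\ne0$ we have $(F,z_j)\in\mathcal O$ and $|z_j|\ge|j||F|^2$. By \eqref{e.energy}, the second term is also holomorphic and bounded by $C|F|$. This proves the claim.

\emph{Step 3.} Lemma~\ref{l.regen}(i) bounds $|F|^{-1}v(F,s|F|^2)$ locally uniformly in $\{\Re s>0\}$. So a sufficiently thin convex neighborhood $U$ of $[0,2s_0]$ has the required extension property for smooth coefficients. For Lipschitz coefficients, mollify $\ba$ and $V$. This preserves Assumption~\ref{a.env}, with $r_0+1$ in place of $r_0$. The corresponding functions $v$ converge on $\mathcal O$ by Subsection~\ref{ss.resolvent}, hence for $s$ near $s_0$. Vitali's theorem gives the extension to $U$, with the same bound.

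The drift is bounded, so $X(t)/t$ is bounded in $L^2$ for $t\ge1$, and $\E^F[X(t)]/t\to\ell(F)$. By \eqref{e.v}, $v(F,z)\to\ell(F)$ as $z\downarrow0$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

\emph{Step 1. The expansion.} Let $f_s(\lambda)=\lambda^{-1}v(\lambda e,s\lambda^2)$. By Proposition~\ref{p.cont}, it is bounded and holomorphic in $s\in U$, and $f_0=\mu_e$. By Proposition~\ref{p.res}, it has a uniform expansion for $s\in[s_0,2s_0]$. Lemma~\ref{l.cont} gives an expansion of $\mu_e$, uniform in $e$ and in the law of the environment. The constant term is holomorphic in $s$ and equals $\Sigma e$ on $[s_0,2s_0]$, so it equals $\Sigma e$ at $s=0$.

\emph{Step 2. Analyticity.} We claim that, for $0<|F_0|\le1$, the velocity extends holomorphically to the complex ball $\{|F-F_0|<c|F_0|\}$, with $|\ell|\le C|F_0|$. Analyticity on all of $\R^d\setminus\{0\}$ then follows from the rescaling used at the start of the proof of Proposition~\ref{p.cont}.

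Put $\lambda=|F_0|$. Let $\Psi$ be a conformal map of the unit disc onto $U$ with $\Psi(0)=s_0$, and let $w_0=\Psi^{-1}(0)$. For $y$ in the polydisc $\mathcal P=\{y\in\CC^d:\max_i|y_i|<1/(2d)\}$, expand
\[
\lambda^{-1}v\bigl(F_0+\lambda y,\Psi(w)\lambda^2\bigr)=\sum_{n\ge0}h_n(y)\,w^n\,.
\]
For $|w|<c$ the argument of $v$ lies in $\mathcal O$. Hence $h_n$ is holomorphic on $\mathcal P$, and $|h_n|\le CC_1^n$ for a constant $C_1>1$. For real $y\in\mathcal P$, Proposition~\ref{p.cont} shows that the left side is bounded and holomorphic on the whole unit disc, so $|h_n(y)|\le C$.

Apply \eqref{e.two} in each of the $d$ variables in turn. On a smaller polydisc we get $|h_n|\le CC_1^{(1-\theta^d)n}$, where $\theta\to1$ as its radius tends to zero. Choose the radius so that $C_1^{1-\theta^d}|w_0|<1$. Then $\sum_nh_n(y)w_0^n$ converges uniformly there, and it equals $\lambda^{-1}\ell(F_0+\lambda y)$ for real $y$. This proves the claim.

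\emph{Step 3. Derivatives.} Let $\mathcal R$ be the remainder in the expansion of $\mu_e$ after the terms of degree at most $N'$. By Step~2, it is holomorphic and bounded on the disc of radius $c|\lambda|$ about each $\lambda$ with $0<|\lambda|\le1$. For $|\lambda|\le1/2$, it is $O(|\lambda|^{N'})$ on the real diameter of that disc. By \eqref{e.two} and Cauchy's estimates,
\[
|\mathcal R^{(j)}(\lambda)|\le C|\lambda|^{\theta N'-j}\,,
\]
with $\theta>0$ independent of $N'$. For $1/2\le|\lambda|\le1$, Cauchy's estimates alone give this bound. Take $N'\ge N/\theta$. A monomial of degree $N$ contains at most $\lfloor N/(\kappa d)\rfloor$ logarithms. So the $j$th derivatives of the terms of degree between $N$ and $N'$ are also bounded by the right side of \eqref{e.main}. \qed

\section{Proof of Theorem~\ref{t.sharp}}\label{s.sharp}

The set $\fM$ is generated under multiplication by
\[
\mathsf x=\lambda,\qquad
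\mathsf y=\begin{cases}\lambda^d\log|\lambda|,&d\text{ even},\\|\lambda|^d,&d\text{ odd},\end{cases}
\qquad\text{and, if $d$ is odd,}\quad\mathsf z=\lambda^{2d}\log|\lambda|\,.
\]
We find an observable whose long-time average contains each generator. Using it to change the clock of the diffusion divides the mobility by the clock rate, and the resulting geometric series produces all the products.

\subsection{Setup}

Take the indicator function of the union of the unit balls centered at the points of a Poisson process of unit intensity. Subtract its mean, and convolve with a smooth probability density supported in $B_1$. The resulting field $b$ is stationary, centered and of range $4$. It satisfies $|b|\le1$ and has bounded derivatives of all orders. Its covariance $\cC(x)=\E[b(0)b(x)]$ is even and nonnegative, and $\int\cC>0$. For $|\beta|,|\delta|\le1/2$, let
\[
g=b(\cdot+5e_1),\qquad A=I+\beta\,b\,e_1\otimes e_1,\qquad m=1+\delta g\,.
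\]
Then $\ba=A/m$ and $V=-\frac12\log m$ satisfy Assumption~\ref{a.env}, uniformly in $(\beta,\delta)$. Write $\mu_{\beta,\delta}$ for the corresponding function $e_1\cdot\mu_{e_1}$. Its constant term is $\bar A_{11}\ge1/2$, which does not depend on $\delta$. From now on $|\lambda|$ is small enough that $\mu_{\beta,\delta}\ge1/4$; by dilation, this restriction does not affect the results of Section~\ref{s.prelim}.

Let $X$ be the diffusion with $\delta=0$ and force $\lambda e_1$. The diffusion with parameter $\delta$ is its time change by the clock $\int_0^tm(X(t'))\,dt'$. Comparing the two laws of large numbers shows that $t^{-1}\int_0^tg(X(t'))\,dt'$ converges almost surely to a deterministic number $\nu_\beta(\lambda)$, and that
\begin{equation}\label{e.clock}
\mu_{\beta,\delta}=\frac{\mu_{\beta,0}}{1+\delta\nu_\beta}\,.
\end{equation}
Since $\fM$ is closed under products, expansions can be multiplied, and divided when the denominator stays away from zero. By Theorem~\ref{t.main}, the functions $\nu_\beta=2(\mu_{\beta,0}/\mu_{\beta,1/2}-1)$ have a uniform expansion with zero constant term.

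Next we expand in $\beta$. We have $\nu_\beta=\lim_{z\downarrow0}z\E[u]$, where now $u$ is the bounded stationary solution of
\[
(2z-\Delta-2\lambda\partial_1)u=2g+\beta(\partial_1+2\lambda)(b\,\partial_1u)\,.
\]
Set
\[
G=(2z-\Delta-2\lambda\partial_1)^{-1},\qquad\cH=2\lambda\partial_1G,\qquad\Theta=\partial_1(\partial_1+2\lambda)G\,.
\]
Then $\lambda\partial_1u=\cH g+\beta\Theta(b\,\lambda\partial_1u)$ and $z\E[u]=\beta\,\E[b\,\lambda\partial_1u]$. The symbols of $\cH$ and $\Theta$ are
\[
\frac{2i\lambda\xi_1}{2z+|\xi|^2-2i\lambda\xi_1}\qquad\text{and}\qquad\frac{-\xi_1^2+2i\lambda\xi_1}{2z+|\xi|^2-2i\lambda\xi_1}\,.
\]
They have modulus at most one and converge pointwise as $z\downarrow0$. By the spectral theorem, $\cH$ and $\Theta$ are contractions of $L^2(\Omega)$ and converge strongly. Therefore
\[
\nu_\beta=\sum_{n\ge1}\beta^n\nu^{(n)},\qquad\nu^{(n)}=\lim_{z\downarrow0}\E\bigl[b\,(\Theta b)^{n-1}\cH g\bigr],\qquad|\nu^{(n)}|\le1\,,
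\]
where $b$ acts by multiplication. Apply Lemma~\ref{l.cont} on $\{|\beta|<3/4\}$. Each coefficient $c_\fm(\nu_\beta)$ is holomorphic in $\beta$. By Cauchy's formula, each $\nu^{(n)}$ has an expansion, and
\begin{equation}\label{e.taylor}
c_\fm(\nu_\beta)=\sum_{n\ge1}\beta^nc_\fm(\nu^{(n)})\,.
\end{equation}

The kernel of $G$ is $e^{-\lambda x_1}K_\omega(x)$, where $\omega=(\lambda^2+2z)^{1/2}$ and $K_\omega(x)=\omega^{d-2}K(\omega|x|)$ is the fundamental solution of $\omega^2-\Delta$. We recall the structure of this Bessel function. There are an entire function $a$ and a constant $c_d\ne0$ such that
\begin{equation}\label{e.bessel}
K(\rho)=\rho^{2-d}a(\rho^2)+\begin{cases}\cE(\rho)\log\rho,&d\text{ even},\\\cE(\rho),&d\text{ odd},\end{cases}
\qquad\cE(|x|)=c_d\int_{S^{d-1}}e^{n\cdot x}\,dn\,.
\end{equation}
The function $\cE$ is even and entire. For odd $d$, moreover, $K(\rho)$ is $e^{-\rho}\rho^{2-d}$ times a polynomial of degree $(d-3)/2$.

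\subsection{The generators occur}

\begin{lemma}\label{l.xy}
The coefficients of $\mathsf x$ and $\mathsf y$ in $\nu^{(1)}$ are nonzero.
\end{lemma}

\begin{proof}
We have
\[
\nu^{(1)}(\lambda)=2\lambda\int\partial_1\bigl(e^{-\lambda x_1}K_{|\lambda|}(x)\bigr)\,\cC(x-5e_1)\,dx\,,
\]
and the integrand is supported in a compact subset of $\{x_1>0\}$. As $\lambda\to0$, the derivative in the integrand tends to $-x_1/(|S^{d-1}||x|^d)$. So the coefficient of $\mathsf x$ is negative. By \eqref{e.bessel}, $e^{-\lambda x_1}K_{|\lambda|}(x)$ is an entire function of $\lambda$ plus $\lambda^{-2}\mathsf y\,e^{-\lambda x_1}\cE(\lambda|x|)$. Since $\partial_1(e^{-\lambda x_1}\cE(\lambda|x|))=-\lambda\cE(0)+O(\lambda^2)$, the coefficient of $\mathsf y$ is $-2\cE(0)\int\cC\ne0$.
\end{proof}

In the next two lemmas $d$ is odd. For functions $k_1,k_2,k_3$ of $\rho=|x|$, define
\[
\cB[k_1,k_2,k_3](\rho)\coloneqq\rho^{d-1}\int_{S^{d-1}}e^{-\rho n_1}\,\bigl[(\partial_1-1)k_1\bigr]\bigl[(\partial_1^2-1)k_2\bigr]\bigl[(\partial_1^2-1)k_3\bigr]\,dn\,,
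\]
where $\partial_1k=n_1k'(\rho)$ and $\partial_1^2k=n_1^2k''(\rho)+(1-n_1^2)k'(\rho)/\rho$ are the derivatives at $x=\rho n$. If the $k_i$ are meromorphic on $\CC$ with no pole other than $0$, then so is $\cB[k_1,k_2,k_3]$. Put $\mathfrak r=\Res_{\rho=0}\cB[K,K,K]$.

\begin{lemma}\label{l.z}
The coefficient of $\mathsf z$ in $\nu^{(3)}$ is $-2\mathfrak r\,(\int\cC)^2$.
\end{lemma}

\begin{proof}
The only monomial of degree at most $2d$ that contains a logarithm is $\mathsf z$. We may therefore restrict to $\lambda>0$, and discard any term that extends to a $C^{2d}$ function on $[0,1]$. Identifying operators with their distributional kernels, $\nu^{(3)}$ is the limit as $z\downarrow0$ of
\[
\iiint\Theta(-x)\,\Theta(x-y)\,\cH(y-x')\,\E\bigl[b(0)b(x)b(y)g(x')\bigr]\,dx\,dy\,dx'\,.
\]
The expectation is the fourth cumulant plus three products of covariances. Since $d$ is odd, $\lambda\mapsto K_\lambda$ extends from $\lambda>0$ to an entire function with values in $L^1_{\rm loc}$. So the limiting kernels $\Theta$ and $\cH$ are entire in $\lambda$ as distributions.

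\emph{Step 1.} We discard three of the four terms. The fourth cumulant is smooth and compactly supported, so its contribution is entire. The term that pairs $0$ with $x$ vanishes, because the middle factor $\Theta$ then acts on a constant. The term that pairs $x$ with $y$ is the distribution $(\cC\Theta)*\Theta*\cH$ tested against $\cC(\cdot-5e_1)$. Here $\cC\Theta$ has compact support, and
\[
\Theta*\cH=\partial_1^2(\partial_1+2\lambda)(2\lambda\,G*G)\,,\qquad2\lambda\,G*G\longrightarrow-e^{-\lambda x_1}\partial_\lambda K_\lambda\quad\text{in }L^1_{\rm loc}\text{ as }z\downarrow0\,.
\]
So this term is entire too.

\emph{Step 2.} With $x'=x+y'$, the remaining term is
\[
\iiint\Theta(-x)\,\Theta(x-y)\,\cH(y-y'-x)\,\cC(y)\,\cC(y'+5e_1)\,dx\,dy\,dy'\,.
\]
The variables $y,y'$ are bounded. Up to an entire function, we may insert a smooth cutoff that vanishes for $|x|\le30$ and equals one for $|x|\ge31$. The integrand is then smooth and decays exponentially, so we may set $z=0$. Away from the origin, each kernel is $|x|^{-d}e^{-\lambda(|x|+x_1)}$ times a polynomial in $\lambda|x|$ and $x_1/|x|$. Hence
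\[
|\partial_\lambda^k\partial_x^\alpha\Theta(x)|+|\partial_\lambda^k\partial_x^\alpha\cH(x)|\le C|x|^{k-d-|\alpha|}(1+\lambda|x|)^Ce^{-\lambda(|x|+x_1)}\,.
\]
The two factors $\Theta$ together supply $e^{-2\lambda|x|}$, which absorbs the powers of $1+\lambda|x|$. Setting $y=y'=0$ in the kernels therefore changes the integrand by a function whose $k$th derivative in $\lambda\in[0,1]$ is $O(|x|^{k-3d-1})$. This is integrable for $k\le2d$. Thus, up to a $C^{2d}$ function, $\nu^{(3)}$ equals
\[
\Bigl(\int\cC\Bigr)^2\int_{|x|>1}\Theta(x)\Theta(-x)\cH(x)\,dx=2\Bigl(\int\cC\Bigr)^2\lambda^{2d}\int_\lambda^\infty\cB[K,K,K](\rho)\,d\rho\,.
\]
Here we used scaling, and the formulas $\cH=2e^{-x_1}(\partial_1-1)K$ and $\Theta=e^{-x_1}(\partial_1^2-1)K$ for $\lambda=1$. The last integral is $-\mathfrak r\log\lambda$ plus a meromorphic function of $\lambda$.
\end{proof}

\begin{lemma}\label{l.residue}
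For every odd $d\ge3$, we have $\mathfrak r\ne0$.
\end{lemma}

\begin{proof}
We express the residue as the density of a positive measure.

\emph{Step 1.} By \eqref{e.bessel}, $K=\cE+S$ with $\cE$ even and $S$ odd. Put $K_\pm=\cE\pm S=K(\pm\,\cdot)$. Replacing $n$ by $-n$ shows that reflecting $k_1,k_2,k_3$ in $\rho$ reflects $\cB[k_1,k_2,k_3]$. So, when $\cB$ is expanded in $\cE$ and $S$, the terms with an even number of factors $S$ are even functions and have no residue.

Terms with one factor $S$ have no residue either. If $S$ is in the first position, there is no pole. Otherwise the pole is at most simple, with residue proportional to the spherical mean of $\partial_1^2|x|^{2-d}$, which is zero. Hence, for all signs $\iota_1,\iota_2,\iota_3$,
\[
\Res\cB[K_{\iota_1},K_{\iota_2},K_{\iota_3}]=\iota_1\iota_2\iota_3\Res\cB[S,S,S]=\iota_1\iota_2\iota_3\,\mathfrak r\,.
\]
Let $\cB_+$ be the sum of the four terms $\cB[K_{\iota_1},K_{\iota_2},K_{\iota_3}]$ with at least two plus signs. Then
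\[
8\,\cB[\cE,\cE,\cE](\rho)=\cB_+(\rho)+\cB_+(-\rho)\,,\qquad\Res\cB_+=\mathfrak r-3\mathfrak r=-2\mathfrak r\,.
\]

\emph{Step 2.} Under surface measure, $n_1$ has a density proportional to the polynomial $(1-t^2)^{(d-3)/2}$ on $[-1,1]$. So $\cB_+$ is a finite sum of terms $\rho^{-j}\int_{-1}^1e^{-\rho(t+q)}P(t)\,dt$, with $j\ge(d-1)/2\ge1$, $q\in\{1,3\}$ and $P$ a polynomial. One integration by parts gives $\cB_+(\rho)=O(|\rho|^{-2})$ at infinity in $\{\Re\rho\ge0\}$.

Integrate the identity of Step~1 along the imaginary axis, passing to the left of the origin. Close the contour to the right for $\cB_+(\rho)$ and to the left for $\cB_+(-\rho)$. We find that the integral
\[
\mathcal J\coloneqq\int_0^\infty\cB[\cE,\cE,\cE](it)\,dt
\]
converges absolutely, and is a nonzero constant times $\mathfrak r$.

\emph{Step 3.} Let $\varpi$ be the image, under $(n,n',n'')\mapsto n+n'+n''$, of the positive measure
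\[
(1-n_1)\bigl(1-(n_1')^2\bigr)\bigl(1-(n_1'')^2\bigr)\,dn\,dn'\,dn''
\]
on $(S^{d-1})^3$. Insert the factor $e^{-\eta t^2}$ in $\mathcal J$ and use the formula for $\cE$ in \eqref{e.bessel}. Up to a nonzero constant, $\mathcal J$ is the limit as $\eta\downarrow0$ of
\[
\int\!\!\int_{\R^d}e^{-\eta|x|^2+ix\cdot(\xi-e_1)}\,dx\,d\varpi(\xi)=\Bigl(\frac\pi\eta\Bigr)^{d/2}\int e^{-|\xi-e_1|^2/(4\eta)}\,d\varpi(\xi)\,.
\]
Since $d\ge3$, there are three unit vectors with first coordinate $1/3$ and sum $e_1$: place their transverse parts at the vertices of an equilateral triangle. They are not parallel, so the sum map is a submersion at this triple, and the density is positive there. Thus $\varpi$ dominates a positive multiple of Lebesgue measure near $e_1$. The limit is positive, and $\mathcal J\ne0$.
\end{proof}

\subsection{All products occur}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
By \eqref{e.taylor} and Lemmas~\ref{l.xy}--\ref{l.residue}, the coefficient of each generator in $\nu_\beta$ is a holomorphic function of $\beta$ that is not identically zero. Fix $\beta\in(0,1/2)$ at which none of them vanishes, and call their values $\alpha_{\mathsf x}$, $\alpha_{\mathsf y}$ and, if $d$ is odd, $\alpha_{\mathsf z}$.

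Every $\fm\in\fM$ can be written uniquely as $\mathsf x^n\mathsf y^j\mathsf z^k$, with $k=0$ if $d$ is even and $j\le1$ if $d$ is odd. Call $q=n+j+k$ its length. Lengths add under multiplication, unless $d$ is odd and the relation $\mathsf y^2=\mathsf x^{2d}$ is used, in which case the length of the product is strictly larger than the sum. As $\nu_\beta$ has no constant term, $\fm$ does not occur in $\mu_{\beta,0}\nu_\beta^{i}$ for $i>q$, and
\[
c_\fm(\mu_{\beta,0}\nu_\beta^q)=\bar A_{11}\,\frac{q!}{n!\,j!\,k!}\,\alpha_{\mathsf x}^n\alpha_{\mathsf y}^j\alpha_{\mathsf z}^k\ne0\,.
\]
By \eqref{e.clock},
\[
c_\fm(\mu_{\beta,\delta})=\sum_{i=0}^q(-\delta)^i\,c_\fm(\mu_{\beta,0}\nu_\beta^i)
\]
is a nonzero polynomial in $\delta$. Since $\fM$ is countable, all but countably many $\delta\in(0,1/2)$ make every coefficient nonzero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.

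\bibitem{BGN} N. Berger, N. Gantert and J. Nagel, The speed of biased random walk among random conductances, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).

\bibitem{BX} A. Bou-Rabee and R. Xu, Quantitative Einstein relation for reversible diffusions in a random environment, arXiv:2605.26082 (2026).

\bibitem{Bou} J. Bourgain, On a homogenization problem, \emph{J. Stat. Phys.} 172 (2018).

\bibitem{CN} J. G. Conlon and A. Naddaf, Green's functions for elliptic and parabolic equations with random coefficients, \emph{New York J. Math.} 6 (2000).

\bibitem{DLP} M. Duerinckx, M. Lemm and F. Pagano, On Bourgain's approach to stochastic homogenization, arXiv:2406.09909 (2024).

\bibitem{FS} A. Faggionato and M. Salvi, Regularity of biased 1D random walks in random environment, arXiv:1802.07874 (2018).

\bibitem{GGN} N. Gantert, X. Guo and J. Nagel, Einstein relation and steady states for the random conductance model, \emph{Ann. Probab.} 45 (2017).

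\bibitem{GMP} N. Gantert, P. Mathieu and A. Piatnitski, Einstein relation for reversible diffusions in a random environment, \emph{Comm. Pure Appl. Math.} 65 (2012).

\bibitem{GO} A. Gloria and F. Otto, The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations, arXiv:1510.08290.

\bibitem{KL} J. Kim and M. Lemm, On the averaged Green's function of an elliptic equation with random coefficients, \emph{Arch. Ration. Mech. Anal.} 234 (2019).

\bibitem{LR} J. L. Lebowitz and H. Rost, The Einstein relation for the displacement of a test particle in a random environment, \emph{Stochastic Process. Appl.} 54 (1994).

\bibitem{LF} S. Leitmann and T. Franosch, Nonlinear response in the driven lattice Lorentz gas, \emph{Phys. Rev. Lett.} 111 (2013), 190603.

\bibitem{MP} P. Mathieu and A. Piatnitski, Steady states, fluctuation--dissipation theorems and homogenization for reversible diffusions in a random environment, \emph{Arch. Ration. Mech. Anal.} 230 (2018).

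\bibitem{Mel} R. B. Melrose, Calculus of conormal distributions on manifolds with corners, \emph{Int. Math. Res. Not.} (1992).

\bibitem{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{Shen} L. Shen, On ballistic diffusions in random environment, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 39 (2003); addendum, 40 (2004).

\bibitem{Sic} J. Siciak, Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\CC^n$, \emph{Ann. Polon. Math.} 22 (1969).

\bibitem{Wei} S. Weinberg, High-energy behavior in quantum field theory, \emph{Phys. Rev.} 118 (1960).

\bibitem{BS} \emph{On the Bourgain--Spencer conjecture for annealed Green's functions}, preprint, arXiv:2612.20372 (2026).

\end{thebibliography}

\end{document}
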